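\documentclass{amsart}

\usepackage{geometry}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defin}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\rest}{\upharpoonright}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\am}{\operatorname{am}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\rk}{\operatorname{rk}}

\title{The Hanf Number for Amalgamation and Certified Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We turn embedding problems for classes that omit types into amalgamation problems. This disproves, in ZFC, the conjecture that $\beth_{(2^\kappa)^+}$ is the Hanf number for amalgamation of abstract elementary classes with L\"owenheim--Skolem number $\kappa$: some universal sentence of $L_{\kappa^+,\omega}$ has amalgamation exactly up to $\beth_{(2^\kappa)^+\cdot 2}$. We then show that no larger value of this kind can be proved to work. After adding a Cohen real, there is a sentence of $L_{\omega_1,\omega}$ whose first failure of amalgamation can be placed above any given cardinal, by a forcing that adds no small sets. In particular, the strongly compact cardinal in the upper bound of Baldwin and Boney cannot be replaced by a measurable or a huge cardinal.
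\end{abstract}

\maketitle

\section{Introduction}

Much of the classification theory of Abstract Elementary Classes (AECs) starts by assuming amalgamation. In first-order model theory, compactness supplies this property in all cardinals at once. An AEC, on the other hand, can have it in some cardinals and lack it in others, and one would like to know how far it must be checked before it holds forever. For the existence of models, Morley's method answers the corresponding question: if the L\"owenheim--Skolem number is $\kappa$, it suffices to check below $\beth_{(2^\kappa)^+}$. Grossberg \cite[Conjecture 9.3]{gr} conjectured that amalgamation also has a Hanf number, and the value proposed for it is again $\beth_{(2^\kappa)^+}$; see \cite{bks}, \cite{klh}, and \cite{bb} for discussion.

Our results are lower bounds, so we work with the weakest version of this number. Set $\am(\kappa)$ to be the least $\mu>\kappa$ such that
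\begin{center}
every AEC $K$ with $LS(K)\leq\kappa$ that has amalgamation in all $\lambda\in[\kappa,\mu)$\\ has amalgamation in all $\lambda\geq\kappa$.
\end{center}
This exists because, up to renaming symbols, there is only a set of such classes. Building on Baldwin, Kolesnikov, and Shelah \cite{bks}, Kolesnikov and Lambie-Hanson \cite{klh} obtained the lower bound $\beth_{\kappa^+}$ and showed that it is exact for their coloring classes. Baldwin and Boney \cite{bb} showed that any strongly compact cardinal above $\kappa$ is an upper bound, and raised the problem of the gap between the two. Boney and Souldatos \cite{bs} showed that joint embedding can alternate all the way up to the first measurable. To our knowledge, however, no AEC was known, even consistently, to have amalgamation up to $\beth_{(2^\kappa)^+}$ and lose it later. We prove the following.

\begin{theorem}\label{zfc-thm}
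Let $\kappa$ be an infinite cardinal and $\gamma=(2^\kappa)^+$. There is a universal sentence $\psi$ of $L_{\kappa^+,\omega}$ such that the AEC $(\mathrm{Mod}\,\psi,\subset)$ has joint embedding and no maximal models, and has amalgamation in $\lambda\geq\kappa$ iff $\lambda\leq\beth_{\gamma+\gamma}$. In particular, $\am(\kappa)>\beth_{(2^\kappa)^+}$.
\end{theorem}

\begin{theorem}\label{force-thm}
Let $r$ be a Cohen real over $V$. In $V[r]$, there is a universal sentence $\psi$ of $L_{\omega_1,\omega}$ with the following properties.
\begin{enumerate}
	\item $(\mathrm{Mod}\,\psi,\subset)$ has amalgamation in every cardinal.
	\item For every regular $\theta>(2^{\aleph_0})^+$, some $<\theta$-closed poset forces that $(\mathrm{Mod}\,\psi,\subset)$ has amalgamation in every $\lambda<\theta$ and fails it in all sufficiently large $\lambda$.
\end{enumerate}
\end{theorem}

The first theorem refutes the proposed value. The second shows that ZFC does not bound $\am(\aleph_0)$ by the first fixed point of the $\beth$ function, by the first measurable, or by any other cardinal of a similar nature (Corollary \ref{nobound-cor}). We do not decide whether ZFC alone gives \emph{some} threshold past which amalgamation in a single cardinal transfers upward; our lower bounds apply to any such threshold. For comparison, recent preprints prove that categoricity has a threshold in ZFC \cite{oa1} and that, under CH, categoricity need not transfer down to $\beth_{(2^{\aleph_0})^+}$ \cite{oa2}.

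Both theorems come from one construction. Its input, which we call \emph{the data}, is an infinite cardinal $\kappa$ together with:
\begin{itemize}
	\item a first-order theory $T$ in a language $L$ of size at most $\kappa$;
	\item a nonempty set $\Gamma$ of at most $\kappa$ unary $L$-types;
	\item a relational language $\tau\subset L$; and
	\item a class $\cN$ of $\tau$-structures that is axiomatized by universal first-order sentences, has a nonempty member, and is closed under free amalgams.
\end{itemize}
Here, if two relational structures agree on their (possibly empty) intersection, their \emph{free amalgam} is formed by taking the union of the universes and of each relation. As usual, $EC(T,\Gamma)$ consists of the models of $T$ omitting every type in $\Gamma$.

\begin{defin}
A nonempty $N\in\cN$ is \emph{embeddable} iff there is a $\tau$-embedding of $N$ into some member of $EC(T,\Gamma)$.
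\end{defin}

The construction is phrased using a notion from Boney \cite{boney}. He observed that structures omitting $\Gamma$ can be averaged over an arbitrary ultrafilter if one keeps only those sequences that omit each type for a fixed reason, called a witness. In his averageable classes the witnesses come for free, and he uses them to obtain compactness. We instead store the witnesses in the structure and arrange that amalgamating requires choosing new ones.

Section \ref{wit-sec} reduces embeddability to a choice of witnesses that can be tested on finite sets. Section \ref{cert-sec} builds from the data a \emph{certified class}, which has amalgamation in $\lambda$ iff all members of $\cN$ of size at most $\lambda$ are embeddable (Theorem \ref{transfer-thm}). Section \ref{ex-sec} gives examples and proves Theorem \ref{zfc-thm}. Section \ref{graph-sec} develops a longer example, a class of colored graphs, and proves Theorem \ref{force-thm}.

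The examples draw on several older ideas. The use of labels on finite sets to control amalgamation comes from \cite{bks} and \cite{klh}. The well-foundedness argument in Section \ref{unary-ex} is modeled on the classical way of pinning down ordinals past $\mu^+$ in $L_{\mu^+,\omega}$ when $\mu$ has uncountable cofinality; see Barwise and Kunen \cite{bk}. Coding a real by a set of forbidden finite structures is due to Henson \cite{henson}. Coloring a pair by a Cohen condition that decides it is the method of Hajnal and Komj\'ath \cite{hk}, and adding a graph with partition properties by a closed forcing is the method of Shelah \cite{sh} and Komj\'ath and Shelah \cite{ks}. We prove the versions that we need.

\section{Properties of Witness Systems}\label{wit-sec}

Fix the data. Adding Skolem functions changes neither the bound on $|L|$ nor the class of embeddable structures. We therefore assume that every substructure of a model of $T$ is elementary.

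\subsection{Witnesses}

We first recall the construction of \cite[Definition 1.1]{boney}. Let $M_i\in EC(T,\Gamma)$ for $i\in I$ and let $U$ be an ultrafilter on $I$. A \emph{witness} for $g\in\prod M_i$ is a choice function $p\in\Gamma\mapsto\phi^p\in p$ such that
$$\{i\in I : M_i\vDash\neg\phi^p(g(i))\text{ for all }p\in\Gamma\}\in U.$$
The \emph{$\Gamma$-ultraproduct} $\prod^\Gamma M_i/U$ is the set of those $[g]_U\in\prod M_i/U$ such that $g$ has a witness. It need not be closed under the functions of $L$. We only need it to contain the substructure generated by a copy of one given $N$, so we prescribe a witness for each term over $N$.

\begin{defin}
Let $N$ be a nonempty $\tau$-structure.
\begin{enumerate}
	\item A \emph{witness system} on $N$ is a function $w$ that assigns a formula $w(t,\ba,p)\in p$ to each $L$-term $t(x_1,\dots,x_n)$ with $n\geq 1$, each $\ba\in N^n$, and each $p\in\Gamma$. We allow dummy variables in terms.
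	\item For nonempty $s\subset N$, we say that $w$ is \emph{sound on $s$} iff there are $M\vDash T$ and a $\tau$-embedding $f:N\rest s\to M$ such that
	$$M\vDash\neg\phi\left(t(f(\ba))\right)$$
	whenever $\ba$ is a tuple from $s$ and $\phi=w(t,\ba,p)$.
\end{enumerate}
\end{defin}

Soundness on $s$ depends only on the restrictions of $N$ and $w$ to $s$, and it passes to nonempty subsets of $s$.

\begin{observation}\label{hull-obs}
In the definition of soundness, we may require $M\in EC(T,\Gamma)$.
\end{observation}

{\bf Proof:} Replace $M$ by the substructure generated by $f(s)$. This is elementary, and each of its elements has the form $t(f(\ba))$, so it fails a formula from each $p\in\Gamma$.\hfill\dag\\

\subsection{Embeddings}

The next result is a version of the local compactness of \cite{boney}. It makes no assumption on $EC(T,\Gamma)$ because the witness system provides the uniformity.

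\begin{theorem}\label{local-thm}
A nonempty $N\in\cN$ is embeddable iff some witness system on $N$ is sound on every nonempty finite subset of $N$.
\end{theorem}

{\bf Proof:} If $f:N\to M\in EC(T,\Gamma)$ is a $\tau$-embedding, let $w(t,\ba,p)$ be any formula of $p$ that $t(f(\ba))$ fails in $M$. Then $w$ is sound on all of $N$.

Conversely, let $w$ be given. Let $I$ be the set of nonempty finite subsets of $N$, and let $U$ be an ultrafilter on $I$ that contains $\{s\in I: a\in s\}$ for every $a\in N$. For each $s\in I$, use Observation \ref{hull-obs} to pick $M_s\in EC(T,\Gamma)$ and $f_s:N\rest s\to M_s$ showing that $w$ is sound on $s$. Extend $f_s$ arbitrarily to a function on $N$ and set
$$f(a):=[s\mapsto f_s(a)]_U.$$
By \L o\'s' Theorem, $f$ is a $\tau$-embedding of $N$ into $\prod M_s/U\vDash T$. Let $M$ be the substructure generated by $f(N)$, so $M\prec\prod M_s/U$.

Each element of $M$ has the form $[s\mapsto t(f_s(\ba))]_U$. The set of $s$ that contain the entries of $\ba$ is in $U$, so $p\mapsto w(t,\ba,p)$ is a witness for this element. Thus,
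$$M\subset{\prod}^\Gamma M_s/U.$$
An element with witness $p\mapsto\phi^p$ fails each $\phi^p$ in $\prod M_s/U$, and hence also in $M$. So $M\in EC(T,\Gamma)$.\hfill\dag\\

\section{Certified Classes}\label{cert-sec}

We want a class in which amalgamating over $N$ forces $N$ to be embeddable. The obvious attempt is to ask certain pairs of points to carry a sound witness system on the whole model. This creates unwanted failures of amalgamation, since a sound witness system on $N$ need not extend to a larger structure, even an embeddable one. We avoid this by asking only that each finite set contain \emph{some} pair whose witnesses are sound on it. Old witness systems then never have to be extended.

Let $\sigma$ be the relational language obtained by adding to $\tau$:
\begin{itemize}
	\item unary predicates $A$ and $B$ and a binary predicate $E$; and
	\item an $(n+2)$-ary predicate $R_{t,p,\phi}$ for each $L$-term $t(x_1,\dots,x_n)$ with $n\geq1$ and each $\phi\in p\in\Gamma$.
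\end{itemize}
Note that $|\sigma|\leq\kappa$.

\begin{defin}\label{cert-def}
Let $M$ be a $\sigma$-structure, $x,y\in M$, and $s\subset M$ be finite and nonempty. The pair $(x,y)$ \emph{certifies} $s$ iff
\begin{enumerate}
	\item[$(a)$] for each $t(x_1,\dots,x_n)$, $\ba\in s^n$, and $p\in\Gamma$, exactly one $\phi\in p$ satisfies $M\vDash R_{t,p,\phi}(x,y,\ba)$; and
	\item[$(b)$] the witness system on $s$ given by these formulas is sound on $s$.
\end{enumerate}
The \emph{certified class} of the data is the class $K$ of $\sigma$-structures $M$ such that
\begin{enumerate}
	\item $M\rest\tau\in\cN$, the sets $A^M$ and $B^M$ are disjoint, and $E^M$ is an equivalence relation; and
	\item every finite $s\subset M$ that lies in one $E^M$-class and meets both $A^M$ and $B^M$ is certified by a pair of elements of $s$.
\end{enumerate}
\end{defin}

A pair that certifies $s$ also certifies its nonempty subsets. The relation $E$ is included only to obtain joint embedding and no maximal models.

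\begin{prop}\label{aec-prop}
$K$ is axiomatized by a universal sentence of $L_{\kappa^+,\omega}$. Thus, $(K,\subset)$ is an AEC with $LS(K)\leq\kappa$. It has joint embedding and no maximal models.
\end{prop}

{\bf Proof:} It is enough to express ``$(x_i,x_j)$ certifies $\{x_1,\dots,x_n\}$'' by a quantifier-free formula of $L_{\kappa^+,\omega}$. This is clear for $(a)$. Given $(a)$, clause $(b)$ says that $T$ is consistent with the $\tau$-diagram of $\{x_1,\dots,x_n\}$ together with the formulas $\neg\phi(t(\bz))$, where $\bz$ is a tuple from this set and $R_{t,p,\phi}(x_i,x_j,\bz)$ holds. By compactness, this is equivalent to the conjunction of all formulas
$$\neg\left(\delta(\bx)\wedge\bigwedge_{k<m}R_{t_k,p_k,\phi_k}(x_i,x_j,\bz_k)\right)$$
such that $\delta$ is a finite conjunction of $\tau$-literals, each $\bz_k$ is a tuple from $\bx$, and
$$T\cup\{\delta(\bx)\}\cup\{\neg\phi_k(t_k(\bz_k)):k<m\}$$
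is inconsistent. There are at most $\kappa$ such formulas.

The last sentence of the proposition holds because $K$ has a nonempty member and is closed under disjoint unions.\hfill\dag\\

\begin{theorem}[Transfer]\label{transfer-thm}
For $\lambda\geq\kappa$, the following are equivalent:
\begin{enumerate}
	\item Every nonempty member of $\cN$ of size at most $\lambda$ is embeddable.
	\item Any $M_0\subset M_1,M_2$ from $K$ of size at most $\lambda$ have a disjoint amalgam in $K$.
	\item $K$ has amalgamation in $\lambda$.
\end{enumerate}
\end{theorem}

{\bf Proof:} For (1) implies (2), we may assume that $M_1\cap M_2=M_0$ and that $M_1\cup M_2$ is nonempty. Let $N\in\cN$ be the free amalgam of $M_1\rest\tau$ and $M_2\rest\tau$. By (1) and Theorem \ref{local-thm}, there is a witness system $w$ on $N$ that is sound on all nonempty finite sets. Form $M$ from the free amalgam of $M_1$ and $M_2$ by making two additions:
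\begin{itemize}
	\item merge an $E^{M_1}$-class and an $E^{M_2}$-class if they contain the same $E^{M_0}$-class; and
	\item for all $x\in M_1-M_0$, $y\in M_2-M_0$, and all $t$, $\ba$, $p$, make $R_{t,p,w(t,\ba,p)}(x,y,\ba)$ true.
\end{itemize}
Every tuple added to a relation meets both $M_1-M_0$ and $M_2-M_0$. So $M_1$ and $M_2$ are substructures of $M$, and clause (1) of Definition \ref{cert-def} holds. Let $s$ be as in clause (2). If $s\subset M_1$ or $s\subset M_2$, then it is certified there and hence in $M$. Otherwise, $s$ contains some $x\in M_1-M_0$ and $y\in M_2-M_0$, and $(x,y)$ certifies $s$ by the choice of $w$. Thus, $M\in K$.

That (2) implies (3) is immediate.

For (3) implies (1), let $N\in\cN$ be nonempty of size at most $\lambda$. Replacing $N$ by a disjoint union of $\lambda$ copies of itself, we may assume that it has size $\lambda$. Expand $N$ to a $\sigma$-structure $M_0$ with one $E$-class and with $A$, $B$, and all $R_{t,p,\phi}$ empty. Let $M_1=M_0\cup\{a\}$ and $M_2=M_0\cup\{b\}$ be extensions by one new point such that
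\begin{itemize}
	\item the $\tau$-reduct is the disjoint union of $N$ and a one-point member of $\cN$;
	\item there is one $E$-class and all $R_{t,p,\phi}$ are empty; and
	\item $A^{M_1}=\{a\}$, $B^{M_2}=\{b\}$, and $B^{M_1}=A^{M_2}=\emptyset$.
\end{itemize}
All three are in $K$, since clause (2) of Definition \ref{cert-def} is vacuous for them. Let $M\in K$ be an amalgam. The images of $a$ and $b$ are distinct because $A^M\cap B^M=\emptyset$, so we may assume $M_1,M_2\subset M$.

Let $s\subset N$ be finite. Some pair $(x,y)$ from $s\cup\{a,b\}$ certifies $s\cup\{a,b\}$. Applying $(a)$ to the term $t=x_1$ and any $p\in\Gamma$, we see that some $R_{t,p,\phi}(x,y,x)$ holds in $M$. So $\{x,y\}$ is contained in neither $M_1$ nor $M_2$, and $(x,y)$ is $(a,b)$ or $(b,a)$.

One of these two pairs certifies every nonempty finite subset of $N$. Indeed, if $(a,b)$ failed on $s_1$ and $(b,a)$ failed on $s_2$, then neither would certify $s_1\cup s_2\cup\{a,b\}$. This pair defines a witness system on $N$ that is sound on every nonempty finite set. By Theorem \ref{local-thm}, $N$ is embeddable.\hfill\dag\\

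\section{Examples}\label{ex-sec}

It remains to find data for which the smallest nonembeddable structure is large. The examples in this section bound the size of a model by the following consequence of the Mostowski collapse.

\begin{fact}\label{collapse-fact}
Suppose that $\in^W$ is an extensional relation on $W$, that $\rho$ is an ordinal, and that $h:W\to\rho$ satisfies $h(x)<h(y)$ whenever $x\in^Wy$. Then $|W|\leq|V_\rho|$.
\end{fact}

\subsection{Pure Sets}

If $\tau$ is empty and $\cN$ is the class of all sets, then Theorem \ref{transfer-thm} says that $K$ has amalgamation in $\lambda$ iff $EC(T,\Gamma)$ has a model of size at least $\lambda$. For instance, let $\alpha<\kappa^+$, let $T$ be the theory of $(V_{\omega+\alpha},\in,\rk)$ with a constant for each ordinal, and let $\Gamma$ consist of the type of an unnamed ordinal. By Fact \ref{collapse-fact}, the certified class has amalgamation in $\lambda\geq\kappa$ iff $\lambda\leq\beth_\alpha$. This recovers the known bound $\am(\kappa)\geq\beth_{\kappa^+}$.

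\subsection{Unary Predicates}\label{unary-ex}

Pure sets cannot take us past $\beth_{(2^\kappa)^+}$, because from there on $EC(T,\Gamma)$ contains arbitrarily large models generated by indiscernibles. However, those models realize at most $\kappa$ types. A structure with $\kappa$ unary predicates can realize $2^\kappa$ types, and we use this to force any model containing it to be well-founded.\\

{\bf Proof of Theorem \ref{zfc-thm}:} Set $\tau=\{U_{n,i}:n<\omega,\ i<\kappa\}$, with each $U_{n,i}$ unary, and let $\cN$ be the class of all $\tau$-structures. The \emph{code} of a point $x$ in a $\tau$-structure is the sequence
$$\left\langle\{i<\kappa:U_{n,i}(x)\}:n<\omega\right\rangle\in\mathcal{P}(\kappa)^\omega.$$
A $\tau$-embedding is an injection that preserves codes.

Set $\chi=\beth_{\gamma+\gamma}=|V_{\gamma+\gamma}|$. Let $W^*$ be the expansion of $(V_{\gamma+\gamma},\in)$ by:
\begin{itemize}
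	\item constants for $\gamma$ and for each ordinal $i\leq\kappa$;
	\item the rank function $\rk$ and the function $\beta\mapsto\gamma+\beta$ on $\gamma$;
	\item a binary function $e$ such that $e(\beta,\cdot):\beta\to\mathcal{P}(\kappa)$ is injective for each $\beta<\gamma$;
	\item a binary function $g$ with values in $\mathcal{P}(\kappa)$ such that each member of $\mathcal{P}(\kappa)^\omega$ equals $\langle g(x,n):n<\omega\rangle$ for $\chi$ many $x$; and
	\item the predicates $U_{n,i}=\{x:i\in g(x,n)\}$.
\end{itemize}
Unspecified values of functions are $\emptyset$. Set $T=Th(W^*)$ and $\Gamma=\{p\}$, where
$$p(x)=\{x\in\kappa\wedge x\neq i:i<\kappa\}.$$
Then $W^*\in EC(T,\Gamma)$ and every code occurs $\chi$ times in $W^*$. So every nonempty $\tau$-structure of size at most $\chi$ is embeddable.

{\bf Claim:} If $W\in EC(T,\Gamma)$ and every code occurs in $W$, then $|W|\leq\chi$.

Since $W$ omits $p$, the members of $\kappa^W$ are exactly the named ones. In particular, the members of $\omega^W$ are the standard natural numbers. By extensionality, a subset of $\kappa$ in the sense of $W$ is determined by the set of $i<\kappa$ that belong to it, so $W$ has at most $2^\kappa$ such subsets.

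We show that the ordinals of $W$ below $\gamma^W$ are well-ordered. If not, there are ordinals $\gamma^W>\beta>\beta_0>\beta_1>\dots$ in $W$. Pick $x\in W$ with code
$$\left\langle\{i<\kappa:W\vDash i\in e(\beta,\beta_n)\}:n<\omega\right\rangle.$$
For each $n<\omega$, the sets $g(x,n)$ and $e(\beta,\beta_n)$ have the same members in $W$, so they are equal. As $\omega^W$ is standard,
$$W\vDash\forall n\in\omega\ \exists\xi,\xi'\left(\xi'<\xi<\beta\wedge e(\beta,\xi)=g(x,n)\wedge e(\beta,\xi')=g(x,n+1)\right).$$
In $W^*$, no $x$ and $\beta<\gamma$ satisfy this formula, since the injectivity of $e(\beta,\cdot)$ would give an infinite descending sequence of ordinals. This contradicts $W\equiv W^*$.

Using $e$ again, each ordinal of $W$ below $\gamma^W$ has at most $2^\kappa$ predecessors. So these ordinals have order type at most $\gamma$. The remaining ordinals of $W$ are order-isomorphic to them by $\beta\mapsto\gamma+\beta$. Thus, the ordinals of $W$ are well-ordered in type at most $\gamma+\gamma$, and Fact \ref{collapse-fact} applied to $\rk^W$ proves the Claim.

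By the Claim, a $\tau$-structure of size $\chi^+$ in which every code occurs is not embeddable. By Theorem \ref{transfer-thm}, the certified class of this data has amalgamation in $\lambda\geq\kappa$ iff $\lambda\leq\chi$. Proposition \ref{aec-prop} gives the rest.\hfill\dag\\

\section{Colored Graphs}\label{graph-sec}

In the previous section, the first failure of amalgamation could be computed from $\kappa$. We now give countable data for which it can be moved by forcing.

\subsection{The Data}

A \emph{colored graph} is a graph in which each edge is either red or blue. We regard it as a structure in the language $\tau$ with two binary predicates. For $n\geq3$, let $C_n$ be the complete graph on $n$ vertices in which the edges of one $n$-cycle are red and all other edges are blue. A \emph{copy} of $C_n$ is a substructure isomorphic to it. We use two properties of these graphs.
\begin{itemize}
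	\item Any two vertices of $C_n$ are adjacent, so a copy of $C_n$ in a free amalgam lies on one side.
	\item No proper substructure of $C_n$ has a red cycle, so $C_n$ contains a copy of $C_m$ only if $m=n$.
\end{itemize}
For $r\in{}^\omega2$, let $\cN_r$ be the class of colored graphs that contain no copy of $C_n$ for any $n\geq3$ with $r(n)=1$. This class is universally axiomatized and closed under free amalgams.

Let $L$ consist of $\tau$, a binary function $d$, and unary predicates $P_k$ for $k<\omega$. Let $\Gamma$ consist of the type $\{\neg P_k(x):k<\omega\}$. Let $T$ say, for each $n\geq3$, that every copy of $C_n$ has distinct vertices $x,y$ with $\bigwedge_{k<n}\neg P_k(d(x,y))$. We write $K_r$ for the certified class of this data, with $\kappa=\aleph_0$ and $\cN=\cN_r$.

\begin{defin}
A \emph{grading} of a colored graph $N$ is a function $c:[N]^2\to\omega$ such that, for all $n\geq3$, every copy of $C_n$ in $N$ contains a pair $u$ with $c(u)\geq n$.
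\end{defin}

\begin{prop}\label{grade-prop}
For infinite $\lambda$, the class $K_r$ has amalgamation in $\lambda$ iff every member of $\cN_r$ of size at most $\lambda$ has a grading.
\end{prop}

{\bf Proof:} By Theorem \ref{transfer-thm}, it suffices to show that a nonempty $N\in\cN_r$ is embeddable iff it has a grading. Suppose $N\subset M\rest\tau$ with $M\in EC(T,\Gamma)$. For $z\in M$, let $h(z)$ be the least $k$ with $z\in P_k^M$. Then
$$c(\{x,y\}):=\max\{h(d(x,y)),h(d(y,x))\}$$
is a grading. Conversely, given a grading $c$, form $M$ by adding isolated vertices $z_k$ to $N$ for $k<\omega$. Set $P_0=N\cup\{z_0\}$ and $P_k=\{z_k\}$ for $k>0$. Set $d(x,y)=z_{c(\{x,y\})}$ for distinct $x,y\in N$, and $d(x,y)=z_0$ otherwise. Then $M\in EC(T,\Gamma)$.\hfill\dag\\

\subsection{Gradings from a Cohen Real}

If $r$ is generic, then any name for a member of $\cN_r$ provides a grading.

\begin{lemma}\label{cohen-lem}
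Let $r\in{}^\omega2$ be generic over $V$ for the poset ${}^{<\omega}2$. In $V[r]$, every member of $\cN_r$ has a grading.
\end{lemma}

{\bf Proof:} Let $N\in\cN_r$. We may assume that its universe is an ordinal $\alpha$. Fix a name $\dot N\in V$ for it and $m_0<\omega$ such that $r\rest m_0$ forces that $\dot N$ is a member of $\cN_{\dot r}$ with universe $\alpha$. For $u\in[\alpha]^2$, let $c(u)$ be the least $m\geq m_0$ such that $r\rest m$ decides whether $u$ is a red edge, a blue edge, or a nonedge of $\dot N$.

Suppose that $s$ is a copy of $C_n$ in $N$ and $c(u)<n$ for all $u\in[s]^2$. Then $m_0<n$ and $r\rest n$ forces that $s$ is a copy of $C_n$ in $\dot N$. The condition $(r\rest n)^\frown\langle1\rangle$ forces this as well. But it also forces $\dot r(n)=1$ and $\dot N\in\cN_{\dot r}$, a contradiction.\hfill\dag\\

\subsection{A Graph with No Grading}

For this subsection, fix any $r\in{}^\omega2$ with infinitely many zeros and a regular $\theta>(2^{\aleph_0})^+$. Set $\mu=2^\theta$ and $\Lambda=\beth_2(\mu^+)^+$. We use the Erd\H{o}s--Rado Theorem in the form $\beth_n(\nu)^+\to(\nu^+)^{n+1}_\nu$ for infinite $\nu$.

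Let $\PP$ be the set of $q\in\cN_r$ whose universe $\dom q$ is a subset of $\Lambda$ of size less than $\theta$. A condition $q'$ \emph{extends} $q$ iff $q$ is a substructure of $q'$. We write $q\rest S$ for the substructure of $q$ on $S\cap\dom q$. If $u$ is a nonedge of $q$ and $\epsilon\in\{\text{red},\text{blue}\}$, then $q[u,\epsilon]$ is the colored graph obtained by making $u$ an edge of color $\epsilon$. Note that $q[u,\epsilon]$ does not extend $q$ and need not be a condition.

Taking unions shows that $\PP$ is $<\theta$-closed. Also, antichains of $\PP$ have size at most $\mu$. Indeed, since $\mu^{<\theta}=\mu$, the $\Delta$-system lemma shows that any $\mu^+$ conditions include two that agree on their intersection, and their free amalgam extends both. The union of a generic filter is a colored graph $Y\in\cN_r$ with universe $\Lambda$.

\begin{lemma}\label{generic-lem}
$\PP$ forces that $Y$ has no grading.
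\end{lemma}

{\bf Proof:} Let $q^-\in\PP$ and let $\dot c$ be a name that every condition forces to be a function from $[\Lambda]^2$ to $\omega$. We find an extension of $q^-$ that forces that $\dot c$ is not a grading. The plan is to find a bound $k$ for the values of $\dot c$ on a set of vertices before placing any edges between them, and only then to build a copy of $C_n$ there with $n>k$.

For each $u\in[\Lambda]^2$, fix a maximal antichain of conditions deciding $\dot c(u)$. Let $S_u$ be the union of $u$, $\dom q^-$, and the universes of the members of this antichain, so $|S_u|\leq\mu$. Then
\begin{enumerate}
	\item[$(*)$] every condition with universe contained in $S_u$ has an extension with universe contained in $S_u$ that decides $\dot c(u)$.
\end{enumerate}
To see this, take a common extension with a member of the antichain and restrict it to $S_u$.

{\bf Claim 1:} There is $H\subset\Lambda$ of size $(2^{\aleph_0})^+$ such that $S_u\cap H=u$ for all $u\in[H]^2$.

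Color each triple $\alpha<\beta<\xi$ from $\Lambda$ by the truth values of
$$\alpha\in S_{\{\beta,\xi\}},\qquad\beta\in S_{\{\alpha,\xi\}},\qquad\xi\in S_{\{\alpha,\beta\}}.$$
There is a homogeneous set of order type $\mu^{++}$. If one of the three statements were true on it, then some $S_u$ would have size at least $\mu^+$. So all three are false, and any subset of size $(2^{\aleph_0})^+$ proves the Claim.

Note that $H$ is disjoint from $\dom q^-$, since $\dom q^-$ is contained in every $S_u$. Call a condition $q$ \emph{separated} iff it extends $q^-$, its universe contains $H$, it has no edges inside $H$, and no vertex has two neighbors in $H$. Adding $H$ to $q^-$ as a set of isolated vertices gives a separated condition. The union of a nonempty chain of fewer than $\theta$ separated conditions is separated.

Let $q$ be separated, $u\in[H]^2$, and $\epsilon$ be a color. Then $(q\rest S_u)[u,\epsilon]$ is a condition, because the new edge lies in no triangle. By $(*)$, we can define
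\begin{center}
$k(q,u,\epsilon):=$ the least $k$ such that some extension of $(q\rest S_u)[u,\epsilon]$\\ with universe contained in $S_u$ forces $\dot c(u)=k$.
\end{center}

{\bf Claim 2:} There is a separated $q^*$ such that $k(q,u,\epsilon)=k(q^*,u,\epsilon)$ for all separated $q$ extending $q^*$, all $u\in[H]^2$, and both colors $\epsilon$.

Fix $u$ and $\epsilon$. The value $k(q,u,\epsilon)$ does not decrease when $q$ is extended. It cannot increase infinitely often along a countable chain of separated conditions, since it is bounded by its value at the union. So every separated condition has a separated extension past which this value is constant. There are fewer than $\theta$ pairs $(u,\epsilon)$. Treating them one at a time, with unions at limit stages and at the end, proves the Claim.

Since $(2^{\aleph_0})^+\to(\aleph_1)^2_{\aleph_0}$, there are an infinite $H'\subset H$ and $k<\omega$ such that $k(q^*,u,\epsilon)\leq k$ for all $u\in[H']^2$ and both $\epsilon$. Pick $n>\max\{k,2\}$ with $r(n)=0$ and $s\subset H'$ of size $n$. List $[s]^2$ without repetition as $\{u_\ell:\ell<m\}$, and choose colors $\epsilon_\ell$ for the pairs $u_\ell$ that make $s$ a copy of $C_n$. We construct conditions $q_\ell$ for $\ell\leq m$ such that
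\begin{enumerate}
	\item $\dom q^*\subset\dom q_\ell$, and $q_\ell\rest\dom q^*$ is obtained from $q^*$ by making $u_i$ an edge of color $\epsilon_i$ for each $i<\ell$;
	\item if a vertex outside $H$ is adjacent in $q_\ell$ to both members of $u\in[H]^2$, then $u=u_i$ for some $i<\ell$; and
	\item for each $i<\ell$, the condition $q_\ell\rest S_{u_i}$ forces $\dot c(u_i)\leq k$.
\end{enumerate}

{\bf This suffices:} By (1) and $H\cap\dom q^-=\emptyset$, the condition $q_m$ extends $q^-$. By (1) and (3), it forces that $s$ is a copy of $C_n$ in $Y$ on which all values of $\dot c$ are less than $n$.

{\bf Construction:} Set $q_0=q^*$. Given $q_\ell$ with $\ell<m$, write $u=u_\ell$, $\epsilon=\epsilon_\ell$, and $S=S_u$.

First, we decide $\dot c(u)$ inside $S$. Since $S\cap H=u$, no $u_i$ with $i<\ell$ is contained in $S$. So $q_\ell\rest S$ and $q^*$ agree on their intersection by (1). Let $q$ be their free amalgam. The neighbors in $H$ of a vertex of $\dom q-\dom q^*$ all lie in $u$, and there is at most one of them by (2). Thus, $q$ is a separated extension of $q^*$, and $q\rest S=q_\ell\rest S$. By Claim 2, $k(q,u,\epsilon)\leq k$. Pick a condition $q'$ with universe contained in $S$ that extends $(q_\ell\rest S)[u,\epsilon]$ and forces $\dot c(u)\leq k$.

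Second, we check that $q_\ell[u,\epsilon]$ is a condition. Suppose that it contains a copy $D$ of $C_j$ with $r(j)=1$. Since $q_\ell\in\cN_r$, we have $u\subset D$. Every other vertex of $D$ is adjacent to both members of $u$, so it lies in $H$ by (2), and then in $s$ by (1). Each pair from $D$ is an edge, so it is some $u_i$ and has color $\epsilon_i$. Hence, $C_n$ contains a copy of $C_j$. This gives $j=n$, contradicting $r(n)=0$.

Now $q_\ell[u,\epsilon]$ and $q'$ agree on their intersection, which is $S\cap\dom q_\ell$. Let $q_{\ell+1}$ be their free amalgam. Clause (1) is clear. Clause (2) holds because old vertices outside $H$ gain no neighbors in $H$, while the neighbors in $H$ of a new vertex lie in $u$. For (3) with $i<\ell$, we have $u\not\subset S_{u_i}$, so $q_{\ell+1}\rest S_{u_i}$ extends $q_\ell\rest S_{u_i}$. For $i=\ell$, we have $q_{\ell+1}\rest S=q'$.\hfill\dag\\

{\bf Proof of Theorem \ref{force-thm}:} In $V[r]$, let $\psi$ be the sentence axiomatizing $K_r$ from Proposition \ref{aec-prop}. It is defined from $r$ and the finite inconsistencies with $T$, so it axiomatizes $K_r$ in every further extension. Part (1) follows from Lemma \ref{cohen-lem} and Proposition \ref{grade-prop}.

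For (2), note that $r$ has infinitely many zeros. Define $\PP$ in $V[r]$ and let $G$ be generic for it. Since $\PP$ is $<\theta$-closed, every member of $\cN_r$ in $V[r][G]$ of size less than $\theta$ is isomorphic to one in $V[r]$. That one has a grading by Lemma \ref{cohen-lem}, and being a grading is absolute. On the other hand, $Y\in\cN_r$ has no grading by Lemma \ref{generic-lem}. By Proposition \ref{grade-prop}, $K_r$ has amalgamation in every $\lambda<\theta$ and fails it in every $\lambda\geq|\Lambda|$.\hfill\dag\\

\subsection{Some Consequences}

The $\Sigma_2$ properties of a cardinal are those that can be verified inside some $V_\beta$. None of them yields a bound for $\am(\aleph_0)$, in the following sense.

\begin{cor}\label{nobound-cor}
Let $\phi(x)$ be a $\Sigma_2$ formula of set theory, let $r$ be a Cohen real over $V$, and let $\delta$ be an infinite cardinal that satisfies $\phi$ in $V[r]$. In some forcing extension of $V[r]$, $\delta$ is still a cardinal satisfying $\phi$, and $\delta<\am(\aleph_0)$.
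\end{cor}

{\bf Proof:} In $V[r]$, use reflection to find $\beta>\delta$ with $|V_\beta|=\beta$ and $V_\beta\vDash\phi(\delta)$. Apply Theorem \ref{force-thm} with $\theta=\beta^+$. In the extension, $\am(\aleph_0)>\theta$, while $V_\beta$ is unchanged and still has size $\beta$. So $V_\beta=H_\beta$ is $\Sigma_1$-elementary in the extension, and $\phi(\delta)$ holds there.\hfill\dag\\

For example, $\phi(x)$ can say that $x$ is the first fixed point of the $\beth$ function. It can also say that $x$ is inaccessible, measurable, or huge, and these properties survive the addition of a Cohen real by the argument of L\'evy and Solovay \cite{ls}. Thus, if such a cardinal is consistent, then it is consistent that it lies below $\am(\aleph_0)$.

Finally, suppose that $\delta$ is strongly compact, so $\am(\aleph_0)\leq\delta$ by \cite{bb}. If we choose $\theta<\delta$, then the whole forcing has size less than $\delta$ and $\delta$ remains strongly compact. So $\am(\aleph_0)$ can be forced above any given cardinal below $\delta$ while the Baldwin--Boney bound stays in place. If we choose $\theta>\delta$, then their theorem shows that $\PP$ destroys the strong compactness of $\delta$. This agrees with the result of Hamkins and Shelah \cite{hs} that small forcing makes strong compactness destructible by closed forcing.

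\end{document}
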